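\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\db}{\bar\partial}
\newcommand{\hc}{\hat c}
\newcommand{\IC}{\mathcal{IC}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\dom}{dom}
\DeclareMathOperator{\Sing}{Sing}
\DeclareMathOperator{\Str}{Str}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}
\newenvironment{stmt}[2]{\par\medskip\noindent #1 \textbf{#2.}\itshape}{\par\medskip}
\newcommand{\pf}[1][Proof]{\par\noindent\textbf{#1.} }

\title{The local Gauss--Bonnet theorem for varieties with arbitrary singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section*{Introduction.}

Cheeger, Goresky and MacPherson [CGM] proposed that square integrable forms on the regular part of a projective variety $V$, in the incomplete metric inherited from projective space, should do for intersection cohomology what smooth forms do for the cohomology of a compact K\"ahler manifold. The cohomological consequences they hoped for were later derived by Saito [S] from the theory of $D$-modules. This left open the analytic question behind the proposal: what does the Laplacian of this metric know about the singularities? Pardon and Stern [PS] began to develop harmonic theory in the incomplete metric itself, and used it to construct a pure Hodge structure on $L_2$-cohomology when the singularities are isolated.

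On a compact manifold, the step after the Hodge theorem is the local index theorem. The heat kernel on $k$-forms blows up on the diagonal as $t\to0$. McKean and Singer [MS] conjectured, and Patodi [Pa] proved, that the alternating sum over $k$ of its traces converges to the Euler form. Alternating sums weighted by powers of $k$ give the other Lipschitz--Killing curvatures [GS], which on a K\"ahler manifold are products of Chern forms with powers of the K\"ahler form. The proofs use the short time expansion of the heat kernel. On a singular variety the metric is in general not conical, its curvature is unbounded, and no such expansion is available (see [GL]).

We prove these theorems here for every projective variety, with no hypothesis on the singularities. The weighted supertraces converge, with an error bounded by a power of $t$. The limit is a sum over the strata of their Chern forms, and the coefficient of a stratum is, up to sign, its multiplicity in the characteristic cycle of the intersection complex. Thus the heat kernel on the regular part recovers the basic microlocal invariant of the $D$-module, and the spectrum determines the degrees of its Chern--MacPherson classes.

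The proof uses no model for the metric and no parametrix. It has two parts. First, Clifford multiplication by a Lipschitz vector field tangent to the strata is an approximate odd symmetry of $d+\delta$. Mostowski's stratifications supply enough such fields, and the Schwarz lemma turns them into a bound: the total variation of the supertrace is at most a power of $|\log t|$. Second, we compare the heat supertrace with the expected limit after a Witten deformation. Both depend polynomially on the derivative of the potential, both are Gaussian in its tangential part, and both compute the same index on small balls. An induction on the strata shows that these properties force them to agree.

Before any of this we must know that $d$ has a unique closed extension, that its cohomology is intersection cohomology, and that the eigenvalues obey a uniform local bound. The first two statements are the $L_2$-Stokes conjecture (see [GL]) and the conjecture of [CGM]. For isolated singularities Ohsawa [O1] proved the second, and Grieser and Lesch [GL] deduced the first from [PS] outside the two middle degrees. A proof of the second in general was put forward in [O2], but later work still lists it as a conjecture [SZ]. We therefore prove all three statements in \S3. The starting point there is the identity of Donnelly and Fefferman [DF] in the form of [PS, 2.13]. We also borrow Ohsawa's approximation by complete metrics and the variational idea of [PS, 2.43].

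The closest earlier results concern metrics with a conical model. Cheeger [C] obtained the Gauss--Bonnet formula from the heat kernel on piecewise flat spaces, and Albin and Gell-Redman [AG] gave a heat equation proof of the index theorem for iterated wedge metrics. For the Fubini--Study metric, Br\"uning and Lesch [BL] expanded the heat trace on curves, Ludwig [Lu] studied the Witten deformation on curves, and Li and Tian [LT] bounded the heat kernel on functions in all dimensions. The measures that appear as our limits belong to the theory of Kashiwara [K] and Fu [F].

\section*{\S1: Statement of the main results.}

Let $P$ be a compact K\"ahler manifold with K\"ahler form $\omega$, for example $\mathbb P^N$ with the Fubini--Study metric. Let $V\subset P$ be a closed reduced analytic subset of pure dimension $n\ge1$, and give $V-\Sing V$ the induced metric. On $L_2$ forms we have the closure $d_{\min}$ of $d$ on smooth forms of compact support, and the operator $d_{\max}$, defined on all $u$ whose distributional derivative is $L_2$. Let $\delta$ be the adjoint of $d_{\max}$ and put
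$$D=d_{\max}+\delta,\qquad \Delta=D^2=\textstyle\bigoplus_k\Delta_k .$$
The forms $u$ such that $u$ and $du$ are square integrable locally on $V$ make up a complex of fine sheaves $\mathcal L^\cdot$. We normalize the middle perversity intersection complex $\IC$ so that it is $\C$, in degree $0$, on the regular part. The Euler characteristic of its stalk at $x$ is written $\chi(\IC_x)$.

Fix a complex analytic Whitney stratification $\mathcal S$ of $V$ with connected strata. For $x\in S\in\mathcal S$ let $\ell_S$ be the complex link of $S$ [GM2], and set
$$m_S=\chi(\IC_x)-\chi(IH^*(\ell_S)).\leqno(1.1)$$
Then $m_S=1$ on open strata, and $(-1)^{n-\dim S}m_S$ is the multiplicity of the conormal variety of $S$ in the characteristic cycle of $\IC$. Let $c_i(S)$ be the Chern forms of the induced metric on $S$, with $c_i=0$ for $i<0$.

\begin{stmt}{1.2}{Theorem A}
The operators $e^{-t\Delta_k}$ are of trace class. There is $a>0$ such that, for $0\le j\le n$ and every Lipschitz function $f$ on $P$,
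$$\frac{j!\,(4\pi t)^j}{(2j)!}\sum_{k=0}^{2n}(-1)^k(k-n)^{2j}\Tr(fe^{-t\Delta_k})
=\sum_{S\in\mathcal S}m_S\int_Sf\,c_{\dim S-j}(S)\wedge\omega^j+O(t^a)$$
as $t\to0$, where $0^0=1$. Moreover
$$\int_{V-\Sing V}\Big|\sum_k(-1)^k\operatorname{tr}e^{-t\Delta_k}(x,x)\Big|\,dx=O(|\log t|^{8n}).\leqno(1.3)$$
\end{stmt}

The case $j=0$ is the local Gauss--Bonnet theorem. For $j=\dim S$ the part of the limit carried by $S$ is $m_S\,\omega^j$, so the heat kernel determines each $m_S$. In particular, the limits all give measure zero to $\Sing V$ if and only if no singular stratum occurs in the characteristic cycle.

\medskip\noindent 1.4 \textbf{Example.} If $S$ has codimension one, and $V$ has multiplicity $\mu$ and $b$ branches along $S$, then $m_S=b-\mu$. For a surface with a cuspidal edge $S$, the limit therefore contains $-c_1(S)$ when $j=0$ and $-\omega|_S$ when $j=1$.
\medskip

We prove Theorem A together with a version for the Witten deformation. By Nash's theorem we may regard $P$ as a Riemannian submanifold of some $\R^\nu$. For $\xi\in\R^\nu$ let $e(\xi)$ and $\iota(\xi)$ be exterior and interior multiplication by the component of $\xi$ tangent to $V$. Put
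$$c(\xi)=e(\xi)-\iota(\xi),\qquad \hc(\xi)=e(\xi)+\iota(\xi).$$
Each $c(\xi)$ anticommutes with each $\hc(\xi')$. Write $\Str$ for the trace on even forms minus the trace on odd forms. For $h>0$ and a smooth map $\alpha:\R^\nu\to\R^\nu$, set
$$A_\alpha=hD+\hc(\alpha),\qquad \mu_h(f,\alpha)=\Str(fe^{-A_\alpha^2}).$$

Let $x\in S$. For $\zeta\perp T_xS$ let $\mathrm{II}_\zeta$ be the second fundamental form of $S\subset\R^\nu$ in the direction $\zeta$, viewed as an endomorphism of $T_xS$. For a $\nu\times\nu$ matrix $M$ let $M_S$ be its compression to $T_xS$. Define
$$k_S(x,\xi,M)=\pi^{-\nu/2}\int_{\zeta\perp T_xS}e^{-|\xi-\zeta|^2}\det(M_S+\mathrm{II}_\zeta)\,d\zeta,\leqno(1.5)$$
$$\kappa(f,\alpha)=\sum_Sm_S\int_Sf(x)\,k_S(x,\alpha(x),\nabla\alpha(x))\,dx .$$
Here and below $\nabla$ is the Euclidean derivative. Thus $\kappa$ is the integral of a Gaussian Thom form [MQ] over the characteristic cycle.

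\begin{stmt}{1.6}{Theorem B}
For smooth $\alpha$ and Lipschitz $f$ we have $\mu_h(f,\alpha)=\kappa(f,\alpha)+O(h^a)$ for some $a>0$.
\end{stmt}

The facts about the $L_2$ complex on which these theorems rest are the following.

\begin{stmt}{1.7}{Theorem C}

a. $d_{\min}=d_{\max}$ on $V-\Sing V$.

b. $\mathcal L^\cdot$ is isomorphic to $\IC$ in the derived category.

c. There is a constant $C$ with the following property. If $0<r\le\rho$, then among the forms in $\dom D$ supported in a given ball of radius $\rho$ there is a subspace of codimension at most $C(\rho/r)^{2n}$ on which $\|u\|\le r\|Du\|$.
\end{stmt}

By \emph{c.}, $\Delta$ has discrete spectrum and $\Tr e^{-t\Delta}=O(t^{-n})$.

\begin{stmt}{1.8}{Corollary}
Let $V\subset\mathbb P^N$ carry the Fubini--Study metric. The spectra of the $\Delta_k$ determine the degrees of all Chern--MacPherson classes of the constructible function $x\mapsto\chi(\IC_x)$. They also determine all intersection Betti numbers of all generic linear sections of $V$.
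\end{stmt}

\pf Take $f=1$ in Theorem A. The tangent bundle of $S$ extends as a Hermitian bundle to the Nash blow-up of $\bar S$. So, up to the normalization of $\omega$, the integral over $S$ is the degree of the $j$-dimensional Chern--Mather class of $\bar S$. Since $\chi(\IC_x)=\sum m_S\operatorname{Eu}_{\bar S}(x)$ by [BDK], the first assertion follows from MacPherson's definition [Ma]. These degrees determine the Euler characteristics of the restrictions of $\IC$ to generic linear sections [Al], and the restrictions are the intersection complexes of the sections. The kernels of the $\Delta_k$ give the intersection Betti numbers of $V$. The Lefschetz hyperplane theorem and Poincar\'e duality [GM1] give the rest. \qed

\medskip
Our results concern the de Rham complex; we make no claim about the index densities of the signature or Dolbeault operators. The proof does not give an explicit value of $a$.

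\section*{\S2. Lipschitz vector fields tangent to the strata}

Throughout, $c$ and $C$ denote small and large positive constants, and $B(x,r)$ is a Euclidean ball. Let $X=X^{2n}\supset\dots\supset X^0\supset X^{-1}=\emptyset$ be a subset of a Euclidean space, filtered by closed subsets such that $X^j-X^{j-1}$ is empty or a manifold of real dimension $j$. The components of these manifolds are the strata. Set
$$\tau_j(x)=\min(1,\dist(x,X^j)),$$
so that $\tau_j=1$ if $X^j$ is empty. A \emph{stratified field} is a Lipschitz vector-valued function on $X$, or on an open subset, which at each point is tangent to the stratum through that point. We need the following property of the filtration.

\medskip\noindent(2.1) \emph{For each $y\in X^j-X^{j-1}$ and each unit vector $e$ tangent to the stratum at $y$, there is a stratified field $v$ on $X$ with $v(y)=e$ and $\Lip v\le C/\tau_{j-1}(y)$.}
\medskip

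Lipschitz stratifications in the sense of Mostowski have this property. To see this, apply the extension theorem [P1, Proposition 1.5] to the field equal to $e$ at $y$ and to $0$ on $X^{j-1}$. We use two existence theorems. A germ of complex analytic set has a Lipschitz stratification with complex analytic $X^j$, in which $X^{2n-2}$ contains a prescribed nowhere dense analytic subset [Mo]. A compact subanalytic set has a subanalytic one, compatible with finitely many prescribed subanalytic subsets [P2], [NV].

The flow $\Phi_t$ of a stratified field $v$ preserves the strata, and $\Lip(\Phi_t-\mathrm{id})\le e^{|t|\Lip v}-1$. Pullback by a bi-Lipschitz map preserves $\dom d_{\max}$ and $\dom d_{\min}$ and commutes with $d$ [GKS]. We therefore have the homotopy formula
$$\Phi_t^*u-u=dI_tu+I_tdu,\qquad I_t=\int_0^t\Phi_s^*\,\iota(v)\,ds,\leqno(2.2)$$
and $\|I_t\|\le C|t|\sup|v|$ when $|t|\Lip v\le1$.

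\begin{stmt}{2.3}{Lemma}
There is $c_0\in(0,1)$ with the following property. Let $x\in X$, $\rho>0$ and $\eta_i=\rho/\tau_{i-1}(x)$, and suppose $\eta_k\le c_0$. Then on $X\cap B(x,\rho)$ there are pointwise orthonormal stratified fields $v_1,\dots,v_k$ with
$$\Lip v_i\le C\eta_i/\rho,\qquad |\la\nabla v_i,v_j\ra|\le C\eta_i\eta_j/\rho\quad\text{almost everywhere.}$$
\end{stmt}

\pf Fix $i\le k$ and a small $c$. Let $j\ge i$ be minimal with $\tau_j(x)\le c\tau_{j-1}(x)$, so that $\tau_{j-1}(x)\ge c^{2n}\tau_{i-1}(x)$. Let $y$ be a nearest point of $X^j$, and extend an orthonormal basis of the tangent space at $y$ by (2.1). The values of these fields at $x$ are orthonormal up to an error $O(c)$. So there is a subspace of dimension at least $i$ whose unit vectors are values at $x$ of stratified fields with Lipschitz constant at most $C/\tau_{i-1}(x)$. We may thus choose $w_1,\dots,w_k$ successively, with $\Lip w_i\le C\eta_i/\rho$ and with the $e_i=w_i(x)$ orthonormal.

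We estimate functions on the ball in the algebra norm $\sup|\cdot|+\rho\Lip$. The matrix $(\la w_i,e_j\ra)$ is $1+E$, where the $i$th row of $E$ is $O(\eta_i)$. Put $w'=(1+E)^{-1}w=w-Ew'$. Then
$$w_i'=e_i+n_i,\qquad n_i\perp e_1,\dots,e_k,\qquad n_i=O(\eta_i).\leqno(2.4)$$
The Gram matrix $G$ of the $w'_i$ has entries $\delta_{ij}+O(\eta_i\eta_j)$, and by the binomial series so does $G^{-1/2}$. Put $v=G^{-1/2}w'$. Then $v_i=e_i+O(\eta_i)$ and $\la v_i,e_j\ra=\delta_{ij}+O(\eta_i\eta_j)$. The second estimate follows from $\la\nabla v_i,v_j\ra=\nabla\la v_i,e_j\ra+\la\nabla v_i,v_j-e_j\ra$. \qed

\begin{stmt}{2.5}{Lemma}
Let $x\in X^k-X^{k-1}$, let $T$ be the tangent space to the stratum at $x$, and let $Y=X\cap(x+T^\perp)$. For $R\le c\tau_{k-1}(x)$ the plane $x+T^\perp$ is transverse to all strata in $B(x,R)$, and there is a homeomorphism $\Psi$ from $\{t\in T:|t|<R\}\times(Y\cap B(x,R))$ onto an open subset of $X$ containing $X\cap B(x,R/2)$. The point $\Psi(t,y)$ lies in the stratum of $y=\Psi(0,y)$, and $\Lip(\Psi(t,y)-t-y)\le1/10$.
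\end{stmt}

\pf The fields (2.4), with $\rho=4R$, project to a constant orthonormal basis of $T$. Let $\Psi(t,y)$ be the result of flowing from $y$ along $w'_1,\dots,w'_k$ for times $t_1,\dots,t_k$. The inverse is obtained by flowing backwards. \qed

\medskip
For $y\in X$ and $r\le1$ consider the following quantitative form of Whitney's condition (b).

\medskip\noindent(W) \emph{For every $x\in X\cap B(y,r)$, the projection of $x-y$ to the tangent space of the stratum through $x$ has length at least $|x-y|/2$.}

\begin{stmt}{2.6}{Lemma}
If \textup{(W)} holds, there is a stratified field $\theta$ on $X\cap B(y,r/2)$ with $\theta(y)=0$, $\Lip\theta\le C$ and $\la\theta(x),x-y\ra=|x-y|^2$.
\end{stmt}

\pf Let $t=|x-y|>0$. Take $j$ minimal with $\tau_j(x)\le c^{j+1}t$, and let $z$ be a point of $X^j$ nearest to $x$. Then $\tau_{j-1}(z)\ge c^jt/2$. By (W) there is a unit tangent vector $e$ at $z$ with $\la e,z-y\ra\ge|z-y|/2$. Its extension $v$ from (2.1) differs from $e$ by $O(c)$ on $B(x,c^{2n+1}t)$. Fix $c$ small. On this ball the field $tv$ has length at most $2t$, has bounded Lipschitz constant, and satisfies $\la tv,\cdot-y\ra\ge t^2/4$. Patch these fields with a Whitney partition of unity on the complement of $y$, and multiply by the function that gives the required inner product. \qed

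\medskip
The time $t$ flow of $\theta$ multiplies the distance to $y$ by $e^t$. By (2.2), restriction from a ball about $y$ to a smaller one is then an isomorphism on the cohomology of $d_{\max}$.

In \S\S4--5 we take $X=V\subset\R^\nu$, with a Lipschitz stratification compatible with $\mathcal S$ and $\Sing V$. We will need three further facts.

\medskip\noindent(2.7) \emph{a.} For $r\le R$, the set $X^j\cap B(x,R)$ is covered by $C(R/r)^j$ balls of radius $r$.

\emph{b.} For $y\in X^k-X^{k-1}$ put $r(y)=c\,\tau_{k-1}(y)^C$. Then (W) holds with $r=r(y)$, and $X^k\cap B(y,r(y))$ is a graph over a domain in its tangent space at $y$, with second derivatives at most $1/r(y)$.

\emph{c.} For $S\in\mathcal S$ let $\Lambda_S=\{(x,\zeta):x\in S,\ \zeta\perp T_xS\}$. Bounded subsets of $\Lambda_S$ have finite $\nu$-dimensional volume.
\medskip

Suppose first that $P$ is embedded real analytically. Then \emph{a.} and \emph{c.} are standard properties of bounded subanalytic sets [YC], [DM]. For \emph{b.}, note that (2.1) implies Verdier's condition (w), hence Whitney's condition (b) [Ve]. The largest admissible radius is therefore a subanalytic function of $y$ which is locally bounded below, and \L ojasiewicz's inequality applies. This argument works with any constant less than $1$ in place of the $1/2$ in (W). So (2.1) and (2.7) persist, with other constants, in any smooth embedding of $P$, and in particular in the isometric one.

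\section*{\S3. The $L_2$ complex on a variety with arbitrary singularities}

In this section we prove Theorem C. It will follow from local statements which are invariant under quasi-isometry. So let $X$ be an analytic set of pure dimension $n$ near $0\in\C^N$, with the Euclidean metric unless another is named. Let $Z\supset\Sing X$ be a nowhere dense analytic subset. Forms are defined on $X-Z$, and $d$ and $\delta$ are taken in the sense of distributions there.

We say that \emph{Stokes' theorem holds} on an open set $X'\subset X$ if every $u\in\dom d_{\max}$ with compact support in $X'$ lies in $\dom d_{\min}$. This property is local on $X'$. If it holds for $Z$, it holds for any smaller $Z$, and the sheaves $\mathcal L^\cdot$ are the same.

Let $J$ act on $(p,q)$-forms by $i^{p-q}$, and put $d^c=J^{-1}dJ$ and $\delta^c=J^{-1}\delta J$. Let $L$ and $\Lambda$ be exterior and interior multiplication by the K\"ahler form. Set $Q(u)=\|du\|^2+\|\delta u\|^2$. For a real function $\phi$ set
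$$Q_\phi(u)=\|du+d\phi\wedge u\|^2+\|\delta u+\iota(d\phi)u\|^2=Q(u)+\big\||d\phi|\,u\big\|^2+C_\phi(u),$$
where $C_\phi(u)=2\operatorname{Re}\big[(du,d\phi\wedge u)+(\delta u,\iota(d\phi)u)\big]$.

\begin{stmt}{3.1}{Lemma}
Let $B$ be a ball about $0$, with $X$ defined near $\bar B$. Let $B'$ be $B$ or $B-\{0\}$, and give it a complete K\"ahler metric. Suppose Stokes' theorem holds on $X\cap B'$. Then $d_{\min}=d_{\max}$ on $X\cap B'$ in the induced metric, and $\dom d\cap\dom\delta$ is the $Q$-orthogonal sum of its $(p,q)$-components. If $u$ lies in this space and has compact support in $X\cap B'$, and $\phi$ is smooth on $B'$, then
$$C_\phi(u)+C_\phi(Ju)=2\,([dd^c\phi,\Lambda]u,u).\leqno(3.2)$$
If $u$ also has pure type, then
$$\|\partial u\|^2+\|\partial^*u\|^2=\|\db u\|^2+\|\db^*u\|^2 .\leqno(3.3)$$
\end{stmt}

\pf Completeness provides cutoff functions on $B'$ with small gradient, so $d_{\min}=d_{\max}$. Write $Z=\{F=0\}$ with $F$ a holomorphic map and $|F|<1/e$. Adding $\epsilon\,dd^c(-\log(-\log|F|^2))$ to the K\"ahler form gives complete K\"ahler metrics on $(X-Z)\cap B'$, which converge smoothly on compact sets as $\epsilon\to0$.

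Let $f$ be a smooth form of pure type with compact support in $(X-Z)\cap B'$. Then $u_\epsilon=(1+\Delta_\epsilon)^{-1}f$ has the same type. The norms of $u_\epsilon$, $du_\epsilon$, $\delta_\epsilon u_\epsilon$, $d\delta_\epsilon u_\epsilon$ and $\delta_\epsilon du_\epsilon$ in the $\epsilon$-metric are bounded. A local weak limit $u$ therefore solves $(1+\Delta)u=f$, and $u,du,\delta u,d\delta u,\delta du$ are $L_2$. Since $d_{\min}=d_{\max}$, this means $u=(1+D^2)^{-1}f$. So $D^2$ commutes with the projections to types, which proves the second assertion.

In particular $d^cu$ and $\delta^cu$ are $L_2$. The K\"ahler identities $\delta L=L\delta-d^c$ and $d\Lambda=\Lambda d+\delta^c$ show that $Lu\in\dom\delta$ and $\Lambda u\in\dom d$. Put $\beta=d^c\phi$ and write $dd^c\phi\wedge{}=d\,e(\beta)+e(\beta)d$. Integrating by parts gives
$$([dd^c\phi,\Lambda]u,u)=(\beta\wedge\Lambda u,\delta u)+(\beta\wedge d\Lambda u,u)-(\beta\wedge u,\delta Lu)-(\beta\wedge du,Lu).$$
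By the same identities and $[\Lambda,e(\beta)]=-\iota(d\phi)$, the right side equals
$$(\iota(d\phi)u,\delta u)+(du,d\phi\wedge u)+(\beta\wedge u,d^cu)+(\delta^cu,\iota(\beta)u).$$
Taking real parts gives (3.2). Finally, $(du,\delta Lu)=0=(d\Lambda u,\delta u)$ gives $(du,d^cu)+(\delta^cu,\delta u)=0$, which for pure type is (3.3). \qed

\medskip
Near any compact subset of $B-\{0\}$, the Euclidean metric agrees with a complete K\"ahler metric on $B-\{0\}$. To obtain one, add to the potential a convex function of $|z|^2$ which vanishes except near $\partial B$, and a small multiple of $-\log(-\log|z|)$ cut off near $0$. So the conclusions about compactly supported forms hold for the Euclidean metric as well.

In the next two statements $B$ is the unit ball, $r=|z|$, and \emph{Stokes' theorem is assumed on $X\cap B-\{0\}$}. The important feature of the following weighted Hardy inequality is that it includes degree $n-1$.

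\begin{stmt}{3.4}{Proposition}
There is $C_0=C_0(n)\ge1$ with the following property. Let $a_*\ge8C_0$. Let $a$ be a smooth function of $s=\log(1/r)$, equal to $a_*$ for large $s$, with
$$0<a\le a_*,\qquad |a'|\le a^2/(4C_0a_*),$$
and let $\phi=\int_0^sa$. Then every $L_2$ form $v$ of degree $k\le n-1$ with compact support in $X\cap B$ satisfies
$$\|av/r\|^2\le8C_0a_*\,Q_\phi(v).$$
\end{stmt}

\pf We may assume $Q_\phi(v)<\infty$. Suppose first that $v$ vanishes near $0$. Since $Q(Jv)=Q(v)$, identity (3.2) says that $Q_\phi(v)-Q_{-\phi}(Jv)=2([dd^c\phi,\Lambda]v,v)$. We have
$$r^2dd^c\phi=-2a(\omega-dr\wedge d^cr)+a'\,dr\wedge d^cr,$$
$$[dr\wedge d^cr,\Lambda]=e(dr)\iota(dr)+e(d^cr)\iota(d^cr)-|dr|^2,$$
and $[L,\Lambda]=k-n\le-1$. Hence $\mathcal E:=Q_\phi(v)+2\int|a'|r^{-2}|v|^2$ satisfies
$$\mathcal E\ge Q_{-\phi}(Jv)+4\int ar^{-2}\big((1-|dr|^2)|v|^2+|\iota(dr)v|^2+|\iota(d^cr)v|^2\big).\leqno(3.5)$$

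Write $w\equiv0$ if $\|w\|^2\le Ca_*\mathcal E$ with $C=C(n)$. By (3.5), $\iota(d\phi)v\equiv0$ and $\iota(d^c\phi)v\equiv0$. Both $Q_\phi(v)$ and $Q_{-\phi}(Jv)$ are at most $\mathcal E$. It follows that $\delta v\equiv\delta^cv\equiv0$, that $dv+d\phi\wedge v\equiv0$, and that $d^cv-d^c\phi\wedge v\equiv0$. For the component $v_p$ of type $(p,k-p)$ these relations read
$$\partial^*v_p\equiv\db^*v_p\equiv0,\qquad\db v_p+\partial\phi\wedge v_{p-1}\equiv0,\qquad\partial v_p+\db\phi\wedge v_{p+1}\equiv0 .$$
Apply (3.3) to $v_p$. Since the contractions of $v$ with $\partial\phi$ and $\db\phi$ are $\equiv0$, we get
$$\big\||d\phi|\,v_{p+1}\big\|\le\big\||d\phi|\,v_{p-1}\big\|+C(a_*\mathcal E)^{1/2}$$
for every integer $p$. As $v_p=0$ for $p<0$, induction gives $|d\phi|\,v\equiv0$. Now $|d\phi|=a|dr|/r$, so the term with $1-|dr|^2$ in (3.5) completes this to $\|av/r\|^2\le C_0a_*\mathcal E$. The hypothesis on $a'$ lets us absorb the last term of $\mathcal E$:
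$$\|av/r\|^2\le2C_0a_*Q_\phi(v).$$

Cutting off at radius $\epsilon\to0$ extends this inequality to all $v$ with $v/r\in L_2$. For general $v$, apply it to $\chi v$, where $\chi=\min(1,r/\epsilon)$:
$$\|a\chi v/r\|\le(2C_0a_*)^{1/2}\big(Q_\phi(v)^{1/2}+\|\chi v/r\|_{L_2(r<\epsilon)}\big).$$
For small $\epsilon$ we have $a=a_*\ge2(2C_0a_*)^{1/2}$ on $r<\epsilon$, so the last term can be absorbed. Let $\epsilon\to0$. \qed

\begin{stmt}{3.6}{Lemma}
Let $u$ have degree at most $n-1$ and compact support in $X\cap B$. Suppose $r^bu$ and $r^bdu$ are $L_2$, where $b\ge0$ is an integer.

a. If $b=0$, then $u\in\dom d_{\min}$.

b. If $b\ge1$, there is $u'$ with compact support in $X\cap B$ such that $du'=du$ and $r^{b-1}u'\in L_2$.
\end{stmt}

\pf Fix $a_*\ge\max(b,8C_0)$. The condition on $a'$ in 3.4 only bounds the derivative of $1/a$. So there are functions $a_j\ge b$ as in 3.4 which converge to $b$ locally uniformly in $s$. The weights $w_j=e^{-\phi_j}$ satisfy $w_j\le r^b$ and converge to $r^b$ in $C^1$ away from $0$.

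Let $\beta_j$ minimize $\|w_j(u-d\beta)\|^2+\|w_j\beta\|^2$ among all forms $\beta$ on $X\cap B$, and put $u_j=u-d\beta_j$. The minimum is at most $\|r^bu\|^2$. The Euler--Lagrange equation is $\delta(w_j^2u_j)=w_j^2\beta_j$, and it implies $\delta(w_j^2\beta_j)=0$. Hence $Q_{\phi_j}(w_ju_j)$ and $Q_{\phi_j}(w_j\beta_j)$ are bounded in $j$. Let $\eta$ have compact support in $B$ and equal $1$ near $\{0\}\cup\supp u$. By 3.4,
$$\|a_j\eta w_ju_j/r\|+\|a_j\eta w_j\beta_j/r\|\le C.\leqno(3.7)$$
After passing to a subsequence, $\beta_j$ converges weakly to some $\beta$ on compact subsets of $X\cap B-\{0\}$.

If $b\ge1$, then (3.7) shows that $u'=u-d(\eta\beta)=\eta(u-d\beta)-d\eta\wedge\beta$ has the required properties.

Let $b=0$. Since $|dw_j|\le a_jw_j/r$, the forms $\eta w_ju_j$ and $\eta w_j\beta_j$ are bounded in the graph norm of $d$. Each of them remains $L_2$ after division by $r$. It can therefore be approximated by forms vanishing near $0$, and so lies in $\dom d_{\min}$. Thus
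$$\eta w_ju_j+d(\eta w_j\beta_j)=w_ju+d(\eta w_j)\wedge\beta_j$$
is a bounded sequence in $\dom d_{\min}$. Its weak limit is $u+d\eta\wedge\beta$. The second summand lies in $\dom d_{\max}$ and vanishes near $0$, so it lies in $\dom d_{\min}$. Hence so does $u$. \qed

\medskip
\pf[Proof of Theorem C, parts a.\ and b] We show by induction on $n$ that Stokes' theorem holds and that $\mathcal L^\cdot\cong\IC$. The second assertion is local too, by the axiomatic characterization of $\IC$ in [GM1]. The case $n=0$ is trivial.

Take a complex Lipschitz stratification of $X$ near $0$, and enlarge $Z$ to $X^{2n-2}$. Near a point of a stratum of positive dimension, 2.5 identifies $X$ with the product of a ball and an analytic set $Y$ of smaller dimension. Fourier series in the ball variable approximate a compactly supported form, in graph norm, by sums of products. So Stokes' theorem for $Y$ implies it for the product. By the Poincar\'e lemma in the ball variable, $\mathcal L^\cdot$ is quasi-isomorphic to the pullback of $\mathcal L^\cdot_Y$, hence to $\IC$.

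We may therefore assume that $\{0\}$ is a stratum and that both assertions hold on $U-\{0\}$, where $U=X\cap B$ and $B$ is a small ball, rescaled to radius $1$. Lemma 3.6a gives Stokes' theorem in degrees at most $n-1$. Let $u\in\dom d_{\max}$ have compact support and degree $k\ge n$. Then $u\in\dom d_{\min}$ if and only if $\int d(u\wedge w)=0$ for all compactly supported $w\in\dom d_{\max}$ of degree $2n-1-k$. Such $w$ lie in $\dom d_{\min}$, so Stokes' theorem holds in all degrees.

It remains to show that the costalk cohomology of $\mathcal L^\cdot$ at $0$ vanishes in degrees $\le n$, and the stalk cohomology in degrees $\ge n$. Condition (W) holds near a point stratum. Let $\Phi_t$ and $I_t$ belong to the field $\theta$ of 2.6.

The sections of $\mathcal L^\cdot$ over $U-\{0\}$ that vanish near $\partial U$ form an acyclic complex, with contracting homotopy $-I_\infty$. So the costalk cohomology is $H^*_c(U;\mathcal L^\cdot)$. Let $g$ be a closed $L_2$ form of degree at most $n$ with compact support in $U$. Then $g=du$ with $u=-I_\infty g$. The form $\Phi_t^*\iota(\theta)g$ has norm at most $Ce^{Ct}\|g\|$ and is supported in $r\le e^{-t}$. So $r^bu\in L_2$ for some integer $b$. After $b$ applications of 3.6b, $g$ has an $L_2$ primitive with compact support. Thus
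$$H^k_c(U;\mathcal L^\cdot)=0\qquad(k\le n).\leqno(3.8)$$

Next let $g\in\dom d_{\min}$ be closed on $U$, of degree at most $n$, and extend it by zero. Then $g=\Phi_1^*g-dI_1g$. The operator $I_1$ preserves $\dom d_{\min}$, and $\Phi_1^*g$ has compact support. So $d_{\min}$ has no cohomology on $U$ in degrees $\le n$. Take adjoints and apply the Hodge star. We find that the complex $d_{\max}$ on $U$ has no harmonic forms in degrees $\ge n$, and has closed range in degrees $>n$. Its range in degree $n$ is also closed provided that the cohomology in that degree is finite dimensional.

To check this, let $g$ be a closed $L_2$ form of degree $n$ whose class in the finite dimensional space $IH^n(U-\{0\})$ is zero. Write $g=d\gamma$ on $U-\{0\}$. If $\eta$ is a cutoff equal to $1$ near $0$, then $g-d((1-\eta)\gamma)$ has compact support. By (3.8), $g$ is exact near $0$, and by the remark after 2.6 it is exact on $U$. So $d_{\max}$ has no cohomology on $U$ in degrees $\ge n$. \qed

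\medskip
For part \emph{c.} we need a Poincar\'e lemma which is uniform up to bounded codimension. Call $(x,r)$ \emph{$C$-good} if the closed $L_2$ forms on $X\cap B(x,Cr)$ have a subspace of codimension at most $C$ whose elements $u$ have primitives on $X\cap B(x,r)$ of norm at most $Cr\|u\|$. In degree $0$, having a primitive means vanishing. Primitives of least norm depend linearly on $u$.

\begin{stmt}{3.9}{Lemma}
For every $C$ there is $C'$ with the following property. Suppose $E\subset X$ is covered by $b$ balls of radius $r$, and $(x,r')$ is $C$-good for all $x\in E$ and $r'\le C'r$. Then the closed $L_2$ forms on the $C'r$-neighborhood of $E$ have a subspace of codimension at most $C'b$ whose elements $u$ have primitives on the $r$-neighborhood of $E$ of norm at most $C'r\|u\|$.
\end{stmt}

\pf We use Weil's \v Cech--de Rham argument. Take a maximal $r$-separated set $\{x_\alpha\}\subset E$. Take functions $\psi_\alpha$ supported in $B(x_\alpha,3r)$, with gradients $O(1/r)$ and with sum $1$ on the $r$-neighborhood of $E$. Choose radii $r_i=O(r)$ with $r_{2n+1}=10r$ and $r_{i-1}=Cr_i+6r$.

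Let $u_\alpha$ be a primitive of $u$ on $B(x_\alpha,r_0)$. If $\alpha_0<\dots<\alpha_i$ have centers at mutual distance at most $6r$, let $u_{\alpha_0\dots\alpha_i}$ be a primitive on $B(x_{\alpha_0},r_i)$ of the closed form $\sum_l(-1)^lu_{\alpha_0\dots\hat\alpha_l\dots\alpha_i}$. Extend this definition antisymmetrically. The process ends when these closed forms have degree $0$ and are required to vanish. Each of the $O(b)$ steps imposes at most $C$ linear conditions on $u$. The norm of $u_{\alpha_0\dots\alpha_i}$ is $O(r^{i+1})$ times that of $u$ on $B(x_{\alpha_0},C'r)$, and these balls have bounded overlap. The required primitive is
$$\sum_i\pm\sum_{\alpha_0,\dots,\alpha_i}\psi_{\alpha_0}\,d\psi_{\alpha_1}\wedge\dots\wedge d\psi_{\alpha_i}\wedge u_{\alpha_0\dots\alpha_i}.\eqno\qed$$

\begin{stmt}{3.10}{Proposition}
There is $C$ such that $(x,r)$ is $C$-good for all $x\in X$ near $0$ and all small $r$.
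\end{stmt}

\pf We show by descending induction on $k$ that $(x,r)$ is $C_k$-good whenever $\tau_{k-1}(x)\ge C_kr$. The case $k=0$ is the proposition. If $\tau_k(x)\ge C_{k+1}r$, the inductive hypothesis applies. Otherwise we move $x$ to a nearest point of $X^k$ and enlarge $r$ by a constant factor. So assume $x\in X^k-X^{k-1}$, and take $Y$ and $\Psi$ from 2.5. Write $Y_R=Y\cap B(x,R)$.

The intersections of $X$, or of $X^k$, with affine planes and small balls form a subanalytic family, and so have finitely many topological types [DM]. This bounds both $\dim IH^*_c(Y_R)$ and the number of points in the finite set $Y_R\cap X^k$. We can therefore choose $R\in[2r,Cr]$ so that $Y_{4R}-Y_{R/2}$ misses $X^k$.

Let $u$ be closed on $X\cap B(x,10R)$. On $\{|t|<R\}\times Y_{3R}$ the Poincar\'e lemma in $t$ gives $\Psi^*u=u'+d\beta$. Here $u'$ is the pullback of a closed form on $Y_{3R}$, and $\|u'\|+\|\beta\|/R\le C\|u\|$. It suffices to find, under boundedly many linear conditions, a primitive of $u'$ on $Y_R$ of norm at most $CR\|u'\|$. If $k=2n$, then $Y_{3R}$ is a finite set of bounded size, and we simply require $u'=0$.

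In general, $\Psi(\{|t|<R\}\times(Y_{2R}-Y_R))$ has distance at least $cR$ from $X^k$. Apply 3.9 to this set, with radius a small fixed multiple of $R$, and average over $t$. Under boundedly many conditions we get $u'=d\gamma$ on $Y_{2R}-Y_R$, with $\|\gamma\|\le CR\|u'\|$. Let $\eta$ be a cutoff equal to $1$ near $\bar Y_R$ with compact support in $Y_{2R}$. Then $u''=u'-d((1-\eta)\gamma)$ is closed, has compact support in $Y_{2R}$, equals $u'$ on $Y_R$, and has norm at most $C\|u'\|$. By Theorem C\emph{b}, boundedly many further conditions make $u''$ the derivative of an $L_2$ form with compact support in $Y_{4R}$.

To estimate a primitive, rescale $B(x,4R)$ to the unit ball. Give it the complete K\"ahler form $dd^c\phi$, where $\phi=-\log(1-|z|^2)$. Then $|d\phi|$ is bounded. For forms $w$ of degree $l$ on $Y_{4R}$, identity (3.2) gives
$$|l-\dim Y|\,\|w\|^2\le C\|w\|\,Q(w)^{1/2}.$$
So the Laplacian is bounded below by a fixed positive constant in every degree but one. The nonzero spectrum of $d\delta$ in one degree equals that of $\delta d$ in the previous degree. Hence every exact form has a primitive of at most $C$ times its norm. On $Y_{2R}$ this metric is comparable to the rescaled Euclidean one. Undoing the rescaling gives the bound $CR\|u'\|$. \qed

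\medskip
\pf[Proof of Theorem C, part c] By compactness, 3.9 and 3.10 apply to all small balls in $V$. Let $u\in\dom D$ be supported in a ball of radius $\rho$. Write $u=u_1+u_2$ orthogonally, with $du_1=0$ and $\delta u_2=0$. By 3.9 and (2.7a), $C(\rho/r)^{2n}$ linear conditions ensure that $u_1=d\beta$ near $\supp u$, with $\|\beta\|\le r\|u_1\|$. Then
$$\|u_1\|^2=(u_1,u)=(\beta,\delta u)\le r\|u_1\|\,\|\delta u\|.$$
By part \emph{a.} the Hodge star preserves $\dom D$. The same argument applied to $*u_2$ gives $\|u_2\|\le r\|du\|$. \qed

\section*{\S4. Cancellation along the strata}

We return to $V\subset\R^\nu$. For a linear map $M$ from a tangent space of $V-\Sing V$ to $\R^\nu$, put
$$\Gamma(M)=\sum_ac(e_a)\hc(Me_a),$$
where $e_a$ is an orthonormal basis of the tangent space. For the inclusion $I$ we have $\Gamma(I)=2(\deg-n)$, where $\deg$ multiplies $k$-forms by $k$.

\begin{stmt}{4.1}{Lemma}
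If $v$ is a stratified field on $V$, then $\hc(v)$ preserves $\dom D$, and
$$D\hc(v)+\hc(v)D=\Gamma(\nabla v).$$
\end{stmt}

\pf The formula holds in the sense of distributions, so only the domain is in question. Let $u\in\dom D$. Clearly $e(v)u\in\dom d$ and $\iota(v)u\in\dom\delta$. Write $T_t=\Phi_t^*$, and let $\dagger$ denote the adjoint. The adjoint of (2.2) is
$$T_{-t}^\dagger u-u=\delta I_{-t}^\dagger u+I_{-t}^\dagger\delta u .$$
The differential of $\Phi_t$ is within $O(t)$ of an isometry, so $T_{-t}^\dagger=*^{-1}T_t*$ is within $O(t)$ of $T_t$ in norm. Subtracting from (2.2), we find $\|dI_tu-\delta I_{-t}^\dagger u\|=O(t)$. The two terms are orthogonal, so $d(I_tu/t)$ is bounded as $t\to0$. Since $I_tu/t\to\iota(v)u$, we get $\iota(v)u\in\dom d$. The Hodge star then gives $e(v)u\in\dom\delta$. \qed

\medskip
From now on all data may depend on $h$, which tends to $0$.

\medskip\noindent 4.2 \textbf{Convention.} A quantity is \emph{moderate} if it is $O(h^{-\epsilon})$ for every $\epsilon>0$. It is \emph{negligible} if it is $O(h^a)$ for some $a>0$. We write $\approx$ for equality up to a negligible error. The Lipschitz norm of a function is $\sup|f|+\Lip f$. A statement proved for all moderate data holds uniformly over data with a common moderate bound, since we may choose nearly the worst case for each $h$. We will use the following principle.

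\medskip\noindent(4.3) \emph{Let $T\ge1$ be moderate. Suppose that, for every moderate $s\ge T$, the quantity $|q|$ is at most $T/s$ plus a negligible error. Then $q$ is negligible.}
\medskip

Otherwise $|q(h_i)|\ge h_i^{1/i}$ along a sequence $h_i\to0$. Taking $s(h_i)=2Th_i^{-1/i}$, and $s=T$ elsewhere, gives a contradiction.

Put $K=|\log h|$ and $\rho=Kh$. Choose a maximal $h$-separated set $\Sigma\subset V$, and a Borel partition of $V$ into cells contained in the balls $B(x,h)$, $x\in\Sigma$. Let $\chi_x$ be the characteristic function of the cell of $x$. Define
$$\varpi(x)=\prod_{j=0}^{2n-1}\min\Big(1,\frac h{\tau_j(x)}\Big)\ \ge h^{2n}.$$

\begin{stmt}{4.4}{Lemma}
$\sum_{x\in\Sigma}\varpi(x)\le CK^{2n}$.
\end{stmt}

\pf Round each $\max(h,\tau_j(x))$ up to a power of two, $t_j$, and put $t_{2n}=h$. At most $CK^{2n}$ sequences $t_0\ge t_1\ge\cdots$ occur. The points with a given sequence are covered by $C\prod_{i<j}(t_i/t_j)$ balls of radius $Ct_j$. This follows by induction on $j$, on applying (2.7a) to $X^{j+1}$ in each of the balls. Taking $j=2n$, we see that these points contribute at most $C$ to the sum. \qed

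\medskip
Fix $x\in\Sigma$ and let $\Omega=V\cap B(x,\rho)$. Let $\mathcal D$ be the closure in $\dom D$ of the forms with compact support in $\Omega$. Extend $\hc$ and $\la\,,\ra$ complex linearly. Given a bounded map $\alpha:\Omega\to\C^\nu$ and a bounded even bundle endomorphism $W$, let $H$ be the operator on $L_2(\Omega)$ defined by the closed sectorial form
$$\big((hD+\hc(\alpha))u,(hD+\hc(\bar\alpha))u'\big)+(Wu,u'),\qquad u,u'\in\mathcal D .$$
For a function $\chi$ with $|\chi|\le\chi_x$, put $Z(\alpha,W)=\Str(\chi e^{-H})$.

If $\alpha$ is real and moderate on $V$, then
$$\Str(\chi e^{-A_\alpha^2})=Z(\alpha,0)+O(h^\infty).\leqno(4.5)$$
Indeed, $A_\alpha$ has propagation speed $h$, so $\cos(tA_\alpha)\chi=\cos(t\sqrt H)\chi$ for $|t|\le K-2$. By the Fourier transform, $(e^{-A_\alpha^2}-e^{-H})\chi$ has norm $O(e^{-cK^2})$. By Theorem C\emph{c}, the $j$th eigenvalue of either heat operator is at most $C\exp(-ch^3j^{1/n})$. So the trace norm is $O(h^\infty)$ as well.

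Now let $\lambda\ge1$ and $\eta_i=\rho/\tau_{i-1}(x)\ge\rho$. Let $k$ be the number of indices $i\in\{1,\dots,2n\}$ with $\lambda\eta_i\le c_0$. Take $v_1,\dots,v_k$ from 2.3 and put $\hc_i=\hc(v_i)$. These are anticommuting, odd, self-adjoint involutions, and by 4.1 they preserve $\mathcal D$. Call a pair $(\beta,W)$ \emph{admissible} if
$$|\beta|\le1,\quad|\la\beta,v_i\ra|\le\lambda\eta_i,\qquad W=W_0+\sum_{i=1}^kW_i,\quad|W_0|\le1,\quad|W_i|\le\lambda\eta_i,$$
where each $W_i$, $0\le i\le k$, is even and commutes with $\hc_l$ for all $l\ne i$. The next proposition is the main estimate of the paper.

\begin{stmt}{4.6}{Proposition}
If $\xi\in\C^\nu$, $|\xi|\le\lambda$, $|\operatorname{Im}\xi|\le1$, and $(\beta,W)$ is admissible, then
$$|Z(\xi+\beta,W)|\le C(\lambda K)^{6n}\varpi(x).$$
\end{stmt}

\pf Let $b_{ai}$ be the part of $\nabla_av_i$ orthogonal to $v_1,\dots,v_k$. Put
$$R_i=\frac h2\sum_ac(e_a)\hc(b_{ai})\hc_i,\qquad R_{ij}=\frac h2\sum_a\la\nabla_av_i,v_j\ra\,c(e_a)\hc_j\hc_i\quad(i<j).$$
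The anticommutator of $\sum R_i+\sum R_{ij}$ with $\hc_l$ is $h\Gamma(\nabla v_l)$. By 4.1 this is also the anticommutator of $hD$ with $\hc_l$. Set $a_i=\la\xi,v_i(x)\ra$ and $P_i=R_i+(\la\xi+\beta,v_i\ra-a_i)\hc_i$. Then
$$hD+\hc(\xi+\beta)=A^0+\sum a_i\hc_i+\sum P_i+\sum R_{ij},$$
where $A^0$ anticommutes with every $\hc_l$. Also $P_i$ anticommutes with $\hc_l$ for $l\ne i$, and $R_{ij}$ does so for $l\ne i,j$. By 2.3, $|P_i|\le C\lambda\eta_i$ and $|R_{ij}|\le C\eta_i\eta_j$.

For $z$ in the polydisc $|z_i|\le1/(\lambda\eta_i)$ define
$$A(z)=A^0+\sum a_i\hc_i+\sum z_iP_i+\sum z_iz_jR_{ij},\qquad W(z)=W_0+\sum z_iW_i .$$
Let $H(z)$ be given by the form $(A(z)u,A(z)^\dagger u')+(W(z)u,u')$ on $\mathcal D$, where $A(z)^\dagger$ is the formal adjoint. Put $F(z)=\Str(\chi e^{-H(z)})$. We want to bound $F(1,\dots,1)$.

We first bound $F$ on the polydisc. There $W(z)$ is bounded by a constant $C$, and so is the difference between $A(z)$ and the symmetric operator $A=hD+\hc(\operatorname{Re}\xi)$. The form is therefore $\|Au\|^2+O(\|Au\|\|u\|+\|u\|^2)$. So $H(z)+C$ is sectorial with a fixed angle, and its real part dominates
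$$c(\|Au\|^2+\|u\|^2)\ge c'\lambda^{-2}(h^2\|Du\|^2+\|u\|^2).$$
By Theorem C\emph{c}, the $j$th eigenvalue of the last form on $\mathcal D$ is at least $c(\lambda K)^{-2}j^{1/n}$. Hence $(H(z)+C)^{-1}$ has Schatten $2n$-norm at most $C(\lambda K)^2$. The operator $(H(z)+C)^{2n}e^{-H(z)}$ is uniformly bounded, by sectoriality. So $F$ is holomorphic and $|F|\le C(\lambda K)^{4n}$.

Next suppose $z_i=0$. Then $A(z)=A'+a_i\hc_i$, where $A'$ anticommutes with $\hc_i$. Since $a_i$ is constant, the cross terms cancel, and the form is
$$(A'u,A'^\dagger u')+a_i^2(u,u')+(W(z)u,u').$$
This is invariant under $\hc_i$. So $\chi e^{-H(z)}$ commutes with an odd involution, and $F(z)=0$.

Thus $F$ is divisible by $z_1\cdots z_k$. The Schwarz lemma gives
$$|F(1,\dots,1)|\le C(\lambda K)^{4n}\prod_{i\le k}\lambda\eta_i\le C(\lambda K)^{4n}\prod_{i=1}^{2n}\min(1,\lambda\eta_i)\le C(\lambda K)^{6n}\varpi(x).\eqno\qed$$

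Take $\lambda=1$, let $\xi$, $\beta$, $W$ vanish, and let $\chi$ be $\chi_x$ times the sign of the pointwise supertrace. Then 4.4, (4.5) and 4.6 prove (1.3), with $t=h^2$.

The admissible pairs form a convex balanced set on which $Z$ is holomorphic. Cauchy's estimate therefore gives the following.

\medskip\noindent(4.7) \emph{Let $\lambda$ be moderate, let $\xi$ be as in 4.6, and let $(2\beta,2W)$ be admissible. Adding to $(\beta,W)$ a negligible multiple of an admissible pair changes $Z(\xi+\beta,W)/\varpi(x)$ by a negligible amount.}
\medskip

Now take $\chi=\chi_x$. Define $k_x(\xi,M)$ to be the Taylor polynomial of degree $6n$, in the matrix $M$, of
$$Z(\xi+M(\cdot-x),0)/\varpi(x).$$

\begin{stmt}{4.8}{Proposition}
Let $\xi$, $M$ and $s$ be real and moderate, and let $f$ have moderate Lipschitz norm.

a. $|k_x|+|\nabla_\xi k_x|\le C\big(K(1+|\xi|+|M|)\big)^C$.

b. If $\alpha$ has moderate $C^2$ norm near $V$, then $\mu_h(f,\alpha)\approx\sum_x\varpi(x)f(x)\,k_x(\alpha(x),\nabla\alpha(x))$.

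c. If $v$ is a stratified field of moderate Lipschitz norm and $v(x)\perp\xi$, then
$$k_x(\xi+v(x),M)\approx e^{-|v(x)|^2}k_x(\xi,M).$$

d. $\Str\big(fe^{-2hs(\deg-n)}e^{-h^2\Delta}\big)\approx\sum_x\varpi(x)f(x)\,k_x(0,sI)$.
\end{stmt}

\pf For a complex matrix $M$ with $|M|\le\lambda\le1/\rho$, the pair $(M(\cdot-x),0)$ is admissible. Part \emph{a.} follows from 4.6 and Cauchy's estimates, with $\lambda=2+|\xi|$. With $\lambda=h^{-1/2}$, the same estimates bound the Taylor remainder by $C(|M|/\lambda)^{6n+1}(\lambda K)^{6n}$. This is negligible, so
$$k_x(\xi,M)\approx Z(\xi+M(\cdot-x),0)/\varpi(x).$$

For \emph{b.}, use (4.5) on each cell. By 4.6 we may replace $f$ there by $f(x)$. By (4.7) we may replace $\alpha$ by its Taylor polynomial of degree one.

Parts \emph{c.} and \emph{d.} follow from one computation. Let $\alpha=\xi+M(\cdot-x)$ and $\gamma=v(x)+M'(\cdot-x)$, with $v$ as in \emph{c.} and $M'$ real and moderate. We claim that
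$$Z(\alpha+\gamma,0)/\varpi(x)\approx e^{-|v(x)|^2}Z(\alpha,h\Gamma(M'))/\varpi(x).\leqno(4.9)$$
Let $T\ge1$ be a moderate bound for all the data, and take $\lambda=CT$. On $\Omega$ put
$$v'=v+\sum_j\la\gamma-v,v_j\ra v_j,\qquad w=\gamma-v'.$$
Then $v'$ is stratified, $w$ is orthogonal to every $v_j$, $|w|\le CT\rho$, and $\Lip w\le CT$. Also
$$|\la\nabla w,v_j\ra|=|\la w,\nabla v_j\ra|\le CT\eta_j .$$
Decompose $\Gamma(\cdot)$ according to the components of its argument along the $v_j$ and orthogonal to them. We see that $(w,0)$ and $(0,h\Gamma(\nabla w))$ are negligible multiples of admissible pairs, and that $(2M(\cdot-x),2h\Gamma(M'))$ is admissible. By (4.7) we may replace $\gamma$ by $v'$ on the left side of (4.9). By 4.1,
$$Z(\alpha+v',0)=Z\big(\alpha,\ |v'|^2+2\la\alpha,v'\ra+h\Gamma(M')-h\Gamma(\nabla w)\big).$$
The scalar term is $|v(x)|^2+O(T^2\rho)$, so a second use of (4.7) proves (4.9).

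The case $M'=0$ is \emph{c.} The case $\alpha=0$, $v=0$, $M'=sI$ gives
$$k_x(0,sI)\approx Z(0,2hs(\deg-n))/\varpi(x).$$
The operator $\deg$ commutes with $\Delta$ and with its localization to $\Omega$. So the argument for (4.5) applies, and \emph{d.} follows as \emph{b.} did. \qed

\section*{\S5. The limit of the heat supertrace}

The functions $k_S$ of (1.5) have the properties just proved for $k_x$. They are polynomials in $M$. They satisfy 4.8\emph{c} exactly, because stratified fields are tangent to $S$. To bound them, put
$$\varpi_S(x)=\int_{\zeta\perp T_xS,\ |\zeta|\le1}\det(1+\mathrm{II}_\zeta^2)^{1/2}\,d\zeta .$$
This function is integrable on $S$ by (2.7c). Expanding the determinant in (1.5) in minors gives
$$|k_S|+|\nabla_\xi k_S|\le C(1+|\xi|+|M|)^C\,\varpi_S(x).\leqno(5.1)$$

The only further link we need between $\mu_h$ and $\kappa$ is that they compute the same index on small balls.

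\begin{stmt}{5.2}{Proposition}
Let $T\ge K$ be moderate. Let $y\in V$ and $\ell\ge1/T$, and suppose \textup{(W)} holds on $B(y,8\ell)$. Let $F_y$ be a cutoff function with $\Lip F_y\le C/\ell$, equal to $1$ on $B(y,\ell)$ and supported in $B(y,3\ell/2)$. Let $\alpha_0$ be an affine map with $|\alpha_0|+|\nabla\alpha_0|\le T$ on $V$. Put $\alpha=\alpha_0+s(\cdot-y)$, where $s\ge T^3$ is moderate. Then
$$\mu_h(F_y,\alpha)\approx\chi(\IC_y)\approx\kappa(F_y,\alpha).$$
\end{stmt}

\pf Let $\theta$ be the field of 2.6, with flow $\Phi_t$, and let $U=V\cap B(y,2\ell)$. Let $D_U$ be the sum of $d_{\max}$ on $U$ and its adjoint, and put $A_U=hD_U+\hc(\alpha)$.

We first bound the spectrum of $D_U$. A closed form $u$ on $U$ equals $\Phi_{-t}^*u-dI_{-t}u$, and $\Phi_{-t}^*u$ is defined on $B(y,2\ell e^t)$. Take $t=C'r/\ell$ and apply 3.9 to $\Phi_{-t}^*u$. For $r\le c\ell$ we find that, under $Cr^{-2n}$ linear conditions, $u$ has a primitive on $U$ of norm at most $Cr\|u\|$. So $D_U$ has at most $Cr^{-2n}$ eigenvalues of modulus less than $c/r$. In particular $\Tr e^{-A_U^2/2}=O(h^{-C})$. A bounded perturbation does not change the index. Hence, by Theorem C\emph{b} and the remark after 2.6,
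$$\Str e^{-A_U^2}=\chi(\IC_y).\leqno(5.3)$$

Next we show that $A_U$ is large away from the center. The inward flow preserves $U$, and $\|\Phi_{-t}^*\|\le1+Ct$ for small $t>0$. Pair (2.2), at time $-t$, with $u\in\dom D_U$, divide by $t$, and let $t\to0$. This gives
$$\operatorname{Re}\big[(\iota(\theta)u,\delta u)+(du,e(\theta)u)\big]\ge-C\|u\|^2 .$$
With $\gamma=s(\cdot-y)$ we obtain
$$\operatorname{Re}\big[(\iota(\theta)u,(h\delta+\iota(\gamma))u)+((hd+e(\gamma))u,e(\theta)u)\big]\ge\int(s|x-y|^2-Ch)|u|^2 .$$
Since $\gamma$ is a gradient, $(hd+e(\gamma))u$ and $(h\delta+\iota(\gamma))u$ are orthogonal. Also $|\theta|\le C\ell$. So if $u$ is supported in $|x-y|\ge\ell/2$, then
$$\|A_Uu\|\ge(cs\ell-T)\|u\|\ge2K\|u\| .$$

Let $u$ be a unit eigenform of $A_U$ with eigenvalue of modulus at most $K$. Take finitely many cutoffs $\psi_0,\psi_1,\dots$ supported in $|x-y|>\ell/2$, with $\psi_0=1$ on $|x-y|\ge\ell$ and $\psi_{i+1}=1$ on $\supp\psi_i$. The last inequality gives $K\|\psi_iu\|\le C(h/\ell)\|\psi_{i+1}u\|$. Hence $\|\psi_0u\|=O(h^\infty)$. There are $O(h^{-C})$ such eigenforms, and the others contribute $O(e^{-K^2/2}h^{-C})$ to the trace. So $\Str((1-F_y)e^{-A_U^2})=O(h^\infty)$. Finite propagation speed shows, as in (4.5), that $\Str(F_ye^{-A_U^2})\approx\mu_h(F_y,\alpha)$. With (5.3), this proves the first relation.

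For the second, consider the map $G(x,\zeta)=\alpha(x)-\zeta$ on the part of $\Lambda_S$ lying over $\bar U$. For a suitable orientation of $\Lambda_S$ its Jacobian has the sign of $\det((\nabla\alpha)_S+\mathrm{II}_\zeta)$. The area formula gives
$$\kappa(F_y,\alpha)=\pi^{-\nu/2}\int_{\R^\nu}e^{-|z|^2}\sum_Sm_S\sum_{G(x,\zeta)=z}\pm F_y(x)\,dz .$$
As in (5.1), the region $|z|\ge K$ contributes $e^{-K^2/2}$ times a moderate quantity.

If $\ell/2\le|x-y|\le2\ell$, then pairing with $\theta(x)$ shows that $|G(x,\zeta)|>K$. This remains true while $\alpha_0$ is scaled to $0$. Moreover $G$ is proper on the closure of $\Lambda_S$, and $\Lambda_S$ is a cycle, because the closure of the conormal bundle of $S$ in $P$ is complex analytic. So for almost all $|z|<K$ the inner sum is a degree, independent of $z$ and $\alpha_0$. Take $\alpha_0=0$ and $z$ small and generic. The double sum then counts the critical points near $y$ of the stratified Morse function $s|x-y|^2/2-\la z,x\ra$, a point of $S$ having weight $(-1)^{\text{index}}m_S$. This count is $\chi(\IC_y)$, by Kashiwara's local index formula [K] or by stratified Morse theory [GM2]. \qed

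\medskip
We now combine the two sides. On the disjoint union of $\Sigma$ and the strata $S$, let $\sigma$ be the measure with mass $\varpi(x)$ at $x\in\Sigma$ and density $\varpi_S$ on $S$. Its total mass is at most $CK^{2n}$. Put $E=k_x$ at $x\in\Sigma$, and $E=-m_Sk_S/\varpi_S$ on $S$. By 4.8\emph{b},
$$\mu_h(f,\alpha)-\kappa(f,\alpha)\approx\int f(x)\,E(x,\alpha(x),\nabla\alpha(x))\,d\sigma .\leqno(5.4)$$
Expand
$$E(x,\xi,M+sI)=\sum_{j=0}^{6n}s^jE_j(x,\xi,M),$$
so that $E_0=E$. Each $E_j$ is a fixed linear combination of the values of the left side at $s=0,\dots,6n$. It is therefore a polynomial in $M$ satisfying 4.8\emph{a} and 4.8\emph{c}.

\begin{stmt}{5.5}{Proposition}
Let $f$, $\xi$ and $M$ be scalar, vector and matrix valued functions on $V$ with moderate Lipschitz norms. Then for every $j$,
$$\int f(x)\,E_j(x,\xi(x),M(x))\,d\sigma\approx0 .$$
\end{stmt}

\pf Let $(k,j)$ denote this assertion for those $f$ on whose support $1/\tau_{k-1}$ has a moderate bound. It is trivial for $k=2n+1$ and for $j>6n$, and we want it for $k=0$. Assume $(k+1,l)$ for all $l$, and $(k,l)$ for $l>j$. We prove $(k,j)$.

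Let $T\ge K$ be a moderate bound for the data, including $1/\tau_{k-1}$ on $\supp f$. Let $s$ be moderate and larger than a high fixed power of $T$. Bounds written $T^C$ below are independent of $s$.

\smallskip
\emph{Step 1: reduction to affine data.} Take a partition of unity subordinate to balls $B(x_i,1/s)$ with bounded overlap. On the $i$th ball replace $M$ by $M(x_i)$, and $\xi$ by $\xi(x_i)+M(x_i)(\cdot-x_i)$. The total error is at most $T^C/s$, and the number of balls is moderate. By (4.3) it suffices to prove $(k,j)$ when $M$ is constant and $\xi=\alpha_0$ is affine with $\nabla\alpha_0=M$. Assume this from now on, with $T$ and $s$ chosen anew.

\smallskip
\emph{Step 2: the index relation.} By (2.7b) we can choose $\ell=T^{-C}$ so that $8\ell\le r(y)$ for all $y\in X^k\cap\supp f$. For such $y$, 5.2 and (5.4) give
$$\int F_y(x)\,E\big(x,\alpha_0(x)+s(x-y),M+sI\big)\,d\sigma\approx0 .$$
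Let $\psi$ be a cutoff with Lipschitz constant $O(s^2)$, equal to $1$ where $\tau_k\le s^{-2}$ and to $0$ where $\tau_k\ge2s^{-2}$. By $(k+1,0)$ we may insert $\psi$ in the integral. Expand $E$ in the $E_l$. The terms with $l>j$ are negligible by $(k,l)$. Dividing by $s^j$, we get, uniformly in $y$,
$$\sum_{l\le j}s^{l-j}\int\psi F_y\,E_l\big(x,\alpha_0(x)+s(x-y),M\big)\,d\sigma\approx0 .$$
Let $\Pi_y$ be the orthogonal projection to the tangent space of $X^k$ at $y$, and put $g(y)=f(y)e^{-|\Pi_y\alpha_0(y)|^2}$. Multiply by $s^kg(y)$ and integrate over $X^k$, which has finite $k$-dimensional volume. The result is
$$\sum_{l\le j}s^{l-j}\int\psi\,J_l\,d\sigma\approx0,\leqno(5.6)$$
where
$$J_l(x)=s^k\int_{X^k}g(y)F_y(x)\,E_l\big(x,\alpha_0(x)+s(x-y),M\big)\,dy .$$

\smallskip
\emph{Step 3: the integral over $y$.} We claim that for $x\in\supp\psi$,
$$J_l(x)\approx\pi^{k/2}f(x)E_l(x,\alpha_0(x),M)+O(T^C/s).\leqno(5.7)$$
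Let $x'$ be a point of $X^k$ nearest to $x$, so that $|x-x'|\le2s^{-2}$. Suppose first that $F_y(x)=0$ for all $y\in X^k\cap\supp f$. Then $J_l(x)=0$ and $f(x')=0$, and (5.7) is clear.

Otherwise $\tau_{k-1}(x')\ge1/(2T)$. Extend an orthonormal basis of the tangent space at $x'$ by (2.1), and let $\Pi$ be the projection to the span of the values of these fields at $x$. Then $|\Pi-\Pi_{x'}|\le T^Cs^{-2}$. By 4.8\emph{c}, for every moderate $\xi$,
$$E_l(x,\xi,M)\approx e^{-|\Pi\xi|^2}E_l(x,\xi-\Pi\xi,M).\leqno(5.8)$$

Take $\xi=\alpha_0(x)+s(x-y)$, where $F_y(x)\ne0$. If $s|x'-y|\ge6T$, then (W) gives $|\Pi\xi|\ge T\ge K$. By (5.8), these $y$ make a negligible contribution to $J_l(x)$.

Parametrize the remaining $y$ by $p=s\Pi_{x'}(x'-y)$. For these $y$ we have $F_y(x)=1$. By (2.7b), up to errors $O(T^C/s)$, we also have $s(x-y)=p$, $s^kdy=dp$ and $g(y)=g(x')$. Here $|\xi|\le CT$, so $E_l$ and $\nabla_\xi E_l$ are $O(T^C)$. By (5.8), up to the errors allowed in (5.7),
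\begin{align*}
J_l(x)&=g(x')\,E_l\big(x,(1-\Pi)\alpha_0(x),M\big)\int e^{-|\Pi_{x'}\alpha_0(x')+p|^2}dp\\
&=\pi^{k/2}f(x)\,e^{-|\Pi\alpha_0(x)|^2}E_l\big(x,(1-\Pi)\alpha_0(x),M\big).
\end{align*}
One more use of (5.8) gives (5.7).

\smallskip
\emph{Step 4: conclusion.} By (5.7), the terms with $l<j$ in (5.6) are $O(T^C/s)$. Hence $\int\psi fE_j(x,\alpha_0,M)\,d\sigma$ is $O(T^C/s)$ plus a negligible error. By $(k+1,j)$ the same is true without $\psi$. The integral then no longer depends on $s$, and (4.3) shows that it is negligible. \qed

\medskip
\pf[Proof of Theorem B] Combine (5.4) with the case $j=0$ of 5.5. \qed

\medskip
\pf[Proof of Theorem A] The trace class property follows from Theorem C\emph{c}, and (1.3) was proved after 4.6. Fix $s\in\R$, and apply 5.5 with $j=0$, $\xi=0$ and $M=sI$. By 4.8\emph{d},
$$\Str\big(fe^{-2hs(\deg-n)}e^{-h^2\Delta}\big)\approx\sum_Sm_S\int_Sf(x)\,k_S(x,0,sI)\,dx .\leqno(5.9)$$
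The coefficients of the polynomial $k_S(x,0,sI)$ are Gaussian averages of the elementary symmetric functions of $\mathrm{II}_\zeta$. These averages are the Lipschitz--Killing curvatures of Weyl's tube formula. The odd ones vanish, and on a K\"ahler manifold the even ones are given by Chern forms [Gr]. With our normalization,
$$k_S(x,0,sI)\,dx=\sum_j\frac{s^{2j}}{\pi^j\,j!}\,c_{\dim S-j}(S)\wedge\omega^j .$$

Since $\Tr e^{-h^2\Delta}=O(h^{-2n})$, the left side of (5.9) differs by $O(h)$ from its Taylor polynomial of degree $2n$ in $s$. Using $2n+1$ values of $s$, we may therefore compare coefficients. Those of $s^{2j}$ give
$$\frac{(2h)^{2j}}{(2j)!}\Str\big(f(\deg-n)^{2j}e^{-h^2\Delta}\big)\approx\frac1{\pi^jj!}\sum_Sm_S\int_Sf\,c_{\dim S-j}(S)\wedge\omega^j .$$
This is the formula of Theorem A with $t=h^2$. By 4.2 the error is uniform over $f$ of Lipschitz norm at most $1$, so the exponent $a$ does not depend on $f$. \qed

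\end{document}
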